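\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{pr}[defi]{Proposition}
\numberwithin{equation}{section}

\title[The bifurcation set in three variables]{Computing the bifurcation set of a polynomial in three complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f:\C^3\to\C$ be an arbitrary polynomial. We prove that a regular value of $f$ is typical if and only if it has no vanishing homology and its fibre has the same fundamental group at infinity as the general fibre. This gives an algorithm which computes the bifurcation set of $f$ exactly.
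\end{abstract}
\maketitle

\section{Introduction.}

Let $f:\C^n\to\C$ be a nonconstant polynomial. By a theorem of Thom \cite{Th}, $f$ becomes a $C^\infty$ fibration once finitely many values are deleted. The values which have to be deleted form the {\it bifurcation set} $B(f)$. It contains the set $K_0(f)$ of critical values. It may also contain regular values, because topology can be lost at infinity, and the basic problem is to decide which ones.

For $n=2$ the Euler characteristic of the fibre decides (Suzuki \cite{Su}, H\`a and L\^e \cite{HL}). Numerical criteria are also known for isolated singularities at infinity \cite{Pa,ST} and for families of curves \cite{JoT}. For an arbitrary polynomial with $n\ge3$ there are estimates from both sides. The set $B(f)$ contains the values with vanishing homology (see \cite{MM} for a recent account). It is contained in the finite set $K(f)$ of generalized critical values, which Jelonek and Kurdyka showed how to compute \cite{JK1,JK2} (see also \cite{JT}). In \cite{JK2} they single out the exact computation for $n\ge3$ as an open problem. We determine $B(f)$ for $n=3$. Write $F_t=f^{-1}(t)$.

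\begin{theo}\label{main}
Let $c$ be a regular value of a nonconstant polynomial $f:\C^3\to\C$. Let $\Delta$ be an open disc centred at $c$ with $\Delta\cap B(f)\subset\{c\}$, and let $t\in\Delta\setminus\{c\}$. The following are equivalent:

(i) $c\notin B(f)$;

(ii) $f$ is a topologically trivial fibration over $\Delta$;

(iii) the inclusions of $F_c$ and $F_t$ in $f^{-1}(\Delta)$ induce isomorphisms in integral homology, and the components of $F_c$ and $F_t$ have isomorphic fundamental groups at infinity.
\end{theo}

\begin{theo}\label{algo}
There is an algorithm which computes $B(f)$ for every nonconstant polynomial $f\in\overline{\Q}[x,y,z]$.
\end{theo}

No assumption is made on the singularities at infinity. As in the work of L\^e and Ramanujam \cite{LR}, the difference between the two fibres is a cobordism. Here it has real dimension four, so the smooth $h$-cobordism theorem is not available. The local problem of this kind, the $\mu$-constant problem for surfaces, was recently solved in \cite{OAI} by comparing Euler characteristics on a semistable minimal model with the Bogomolov--Miyaoka--Yau inequality. Inequality (\ref{bmy}) below is a global form of that comparison.

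At infinity there is a further obstacle: the fibres may contain affine lines, which the minimal model program contracts. In Section 3 we run the program inside the boundary only, and give up projectivity. This fails for ruled fibres. For them we use in Section 4 a Morse theory of one holomorphic function, in the spirit of \cite{Su,NR}. It shows that homology alone suffices when the general fibre is ruled, a topological counterpart of Sathaye's theorem on families of planes \cite{Sa}. Section 5 treats the remaining cases and Section 6 contains the algorithm.

\section{Preliminaries}

\subsection{Families}
A {\it family} is a smooth affine morphism $f:\X\to\Delta$ to a smooth curve with a marked point $0$, whose fibres $F_t$ are connected surfaces. We also use $t$ as a local parameter at $0$. We shrink $\Delta$ and make finite base changes without comment. Thus any algebraic structure on the geometric generic fibre may be assumed to exist on the $F_t$, $t\neq0$, and to depend algebraically on $t$.

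Embed $\X$ as a closed subset of $\C^d\times\Delta$. A {\it core} $N$ of $F_0$ is its intersection with a closed ball so large that the norm has no critical points on $F_0\setminus\Int N$. The $3$-manifold $M_0=\partial N$ is the {\it link at infinity}, and $\pi_1^\infty(F_0)=\pi_1(M_0)$ is a topological invariant of $F_0$.

For small $t$ a connection moves any compact part of $F_0$ into $F_t$ by an embedding $\iota_t$, unique up to isotopy. We may assume that $N_t=\iota_t(N)$ is cut out by the same ball. Removing $\Int N_t$ from a core of $F_t$ leaves a cobordism $W$ from $M_0$ to $M_t$. It is built from $M_0$ with handles of index at most $2$, because the squared norm is strictly plurisubharmonic. We consider two conditions, both unaffected by base change:

\smallskip
(H) $\iota_t:N\to F_t$ induces an isomorphism in integral homology;

(P) for every core $N$ and small $t\neq 0$, $F_t\setminus\Int N_t$ is diffeomorphic to $M_0\times[0,\infty)$.
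\smallskip

Call an open set $U\subset F$ {\it standard} if each compact subset of $U$ is fixed pointwise by some diffeomorphism $U\to F$. Then (P) holds if $\iota_t|_N$ always extends to a diffeomorphism between standard open subsets of $F_0$ and $F_t$. The next lemma is a variant of known criteria \cite{Me,dH}.

\begin{lem}\label{triv}
A family is $C^\infty$ trivial near $0$ if and only if it satisfies (P).
\end{lem}

\begin{proof}
Triviality implies (P) by isotopy extension. Assume (P). Let $\Delta$ be a closed disc such that $f$ is a fibration over $\Delta\setminus0$, and let $Z\subset f^{-1}(\Delta)$ be compact. Over a small disc $|t|\le\delta$ take domains $N_t$ containing $Z\cap F_t$ in their interior. Extend them over $\Delta$ by a trivialization along the radii. We get a compact subbundle whose complement in each fibre is an open collar.

Cover $\{|t|\ge\delta\}$ by finitely many small discs. Over each of them in turn, push the subbundle outwards along the collar until it contains $Z$ there, without shrinking it anywhere. The complement remains an open collar. So $Z$ lies in a compact subbundle, and $f^{-1}(\Delta)$ has an exhaustion by compact subbundles. A connection tangent to all their boundaries is complete, and it trivializes $f$.
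\end{proof}

The main part of the paper is the proof of the following theorem.

\begin{theo}\label{fam}
Let $f$ be a family with trivial relative canonical bundle. If (H) holds and $\pi_1^\infty(F_0)\cong\pi_1^\infty(F_t)$, then (P) holds.
\end{theo}

\begin{ex}{\rm
The hypothesis on $\pi_1^\infty$ is needed here. Let $\{g=0\}\subset\C^3$ be a smooth contractible surface through the origin which is not simply connected at infinity \cite{tDP}. The family $\{t^{-1}g(tz)=0\}$ has central fibre $\C^2$. It satisfies (H) but not (P).}
\end{ex}

\subsection{Three types of affine surfaces}
Let $F$ be a smooth connected affine surface. A {\it completion} of $F$ is a projective dlt pair $(S,D)$ with $D$ reduced and $F=S\setminus D$. Put $L=K_S+D$. We say that $F$ is

-- {\it of nef type} if, in some completion, $L\cdot C\ge0$ for all components $C$ of $D$;

-- {\it ruled} if it has a fibration over an affine curve with general fibre $\C$;

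-- {\it spherical} if, in some completion, $D\cong\PP^1$ contains three singular points of $S$ and $L\cdot D<0$.

\begin{lem}\label{types}
Every $F$ is of one of these types. If $F$ is of nef type, then no completion has a boundary component $C$ with $C^2\ge0$ and $L\cdot C<0$.
\end{lem}

\begin{proof}
Contract components with $C^2<0$ and $L\cdot C<0$ as long as possible. If we do not reach the nef type, some $C$ has $C^2\ge0$ and $L\cdot C<0$. By adjunction $C$ is rational, and its different has degree less than $2$. If the different has three points, then $C=D$ and $F$ is spherical. Otherwise it has at most two points, of which at most one is a node of $D$. A weighted blow-up at one of them (the node if there is one, any point of $C$ if there are none) makes $C^2=0$ and keeps $L\cdot C<0$. Then $C$ supports a fibre of a pencil of rational curves meeting $D$ once, so $F$ is ruled.

For the last assertion, compare the two completions on a common log resolution. There $K+D$ is the pull-back of a divisor which is nef on the boundary, plus an effective divisor. So it has nonnegative degree on the nef pull-back of $C$.
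\end{proof}

We recall the topology of the link at infinity $M$ (see \cite{Ne,AFW1}). If $F$ is spherical, $\pi_1(M)$ is finite.

If $F$ is of nef type, $M$ is a union of Seifert pieces, one for each component $C$ of $D$, and the base orbifold of this piece has Euler characteristic $-L\cdot C\le0$. So $M$ is aspherical and the gluing tori are incompressible. The local fundamental group of $F$ at any point of $D$ injects into $\pi_1(M)$. In particular, the loop around a puncture of a closed curve in $F$ is nontrivial in $\pi_1(M)$. The number
$$\ell(F)=L\cdot D$$
is minus the sum of the Euler characteristics of the hyperbolic base orbifolds in the JSJ decomposition. Hence it depends only on $\pi_1(M)$.

If $F$ is ruled, $M$ is a connected sum of copies of $S^1\times S^2$ and of boundaries of negative definite trees of rational curves, namely the parts of $D$ lying in the degenerate fibres. The summands $S^1\times S^2$ are absent only if the base is $\C$.

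\section{The nef case}

\begin{pr}\label{nef}
Suppose that $F_0$ is of nef type and $\chi(F_t)=\chi(F_0)$. Then $F_t$ is of nef type. If also $\ell(F_t)=\ell(F_0)$, then (P) holds.
\end{pr}

By semistable reduction there is a smooth $\Y\supset\X$, projective over $\Delta$, with reduced central fibre $\Y_0=S+\E$. Here $S$ is the closure of $F_0$ and $\E=\sum E_i$. We have $\Y\setminus\X=\B=\HH+\E$ with $\HH$ horizontal, and $\B+S$ has simple normal crossings. We may assume that the components of $\HH$ have connected fibres and that $\B$ supports a relatively ample divisor $A$. From now on $\Delta$ is a small disc and we work with analytic spaces. Put
$$L=K_{\Y}+\B+S,\qquad L_\eps=L-\eps S .$$
A {\it boundary curve} is a curve in $\B\cap\Y_0$. We shall modify $\Y$, keeping the following properties, first with $\eps=0$ and then with a small $\eps>0$.

\smallskip
(M1) $\Y$ is normal and proper over $\Delta$, the components of $\B+S$ are $\Q$-Cartier, and $(\Y,\B+(1-\eps)S)$ is dlt.

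(M2) $\X=\Y\setminus\B$ is Stein and smooth over $\Delta$, with central fibre $F_0$.

(M3) There is a {\it polarization}: an ample class on each $E_i$, such that the degrees agree on common curves, and a positive number for each component of $\HH\cap S$.

\begin{lem}\label{mmp}
(a) Finitely many steps with $\eps=0$ make $L$ nef on the boundary curves. Each step either leaves $\X$ unchanged, or removes a divisor disjoint from $F_0$ and lowers $\chi(F_t)$.

(b) For small $\eps>0$, finitely many further steps make $L_\eps$ nef on the boundary curves as well. They are crepant for $L$ and change neither $\X$ nor the general fibre of $\Y$.
\end{lem}

\begin{proof}
Take the direct sum of the spaces $N_1(E_i)$ and of one line for each component of $\HH\cap S$, and identify the two classes of each curve in $E_i\cap E_j$. On this space the $\Q$-Cartier divisors and the polarization are linear forms. By (M3) the cones of curves span in it a closed strictly convex cone.

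Suppose that $L_\eps$ is not nef. By the cone theorem for the dlt surfaces $E_i$, there is an $L_\eps$-negative extremal ray $\rr$, cut out by a rational form $\omega$ which is nonnegative on the cone. On each $E_i$, $\omega$ defines the contraction of the curves of $\rr$. We extend these contractions to a projective bimeromorphic morphism $\varphi:\Y\to\Y'$.

{\it Case 1: $B'\cdot\rr<0$ for a component $B'$ of $\B$.} All curves of $\rr$ lie in $B'$, and they can be contracted there. Indeed, if $B'$ is horizontal they form either a negative definite set or the whole central fibre, and in the latter case we take $B'\to\Delta$. Now we use \cite[Theorem 5.8]{DH}, whose proof is local over the target. It says that if $(\Y,B'+\Theta)$ is plt and $B'$ is $\Q$-Cartier, then a contraction of $B'$ for which $-B'$ and $-(K_{\Y}+B'+\Theta)$ are relatively ample extends to a contraction of $\Y$ which is an isomorphism off $B'$. We obtain $\Theta$ by slightly lowering the other coefficients.

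{\it Case 2: $\eps=0$ and $B'\cdot\rr\ge0$ for all components $B'$ of $\B$.} Two components of $\B+S$ meet along disjoint smooth curves. So a curve of $\rr$ lying in $S$ would have nonnegative self-intersection in $S$, contrary to Lemma \ref{types}. Hence $S\cdot\rr\ge0$. Since $S+\E\equiv0$, all vertical components have degree $0$ on $\rr$.

Suppose that the contraction of some $E_i$ is not birational. Then its curves of intersection with the other vertical components belong to $\rr$, and they have self-intersection $0$ in these components. So these components differ from $S$, and their contractions are not birational either. This is impossible, because $\Y_0$ is connected.

Thus every curve of $\rr$ is negative in some $E_i$ and misses the other vertical components. Near it $E_i$ is the whole central fibre. The contraction of $E_i$ has $R^1\mathcal O=0$, so it extends to $\Y$ by \cite[Proposition 11.4]{KM}.

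In both cases every component of $\B+S$ is proportional to $L_\eps$ over $\Y'$, numerically and hence, by the base point free theorem, $\Q$-linearly. In particular we may perturb the pair to a klt one, and the relative log canonical model $\Y^+\to\Y'$ of $L_\eps$ exists (see \cite{Fu2} for both theorems). It satisfies (M1), as for ordinary flips. The form $\omega$ descends to the images of the $E_i$, and $\omega+\delta L_\eps$ is a polarization of $\Y^+$ for small $\delta>0$.

Every contracted curve meets $\B$, since $\X$ is Stein. Those not contained in $\B$ occur only in Case 2, and they form a divisor $G$ disjoint from $F_0$. The Stein set $\X\setminus G$ has complement of codimension at least $2$ in $\Y^+\setminus\B^+$. By Hartogs' theorem the two sets coincide, which gives (M2). Each connected component of $G\cap\Y_t$ is a tree of smooth rational curves, and by the connectedness lemma it meets $\HH$ in exactly one point. So $\chi(G\cap F_t)>0$ if $G\ne\emptyset$.

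A step contracting a divisor lowers the number of $E_i$ or the Picard number of $\Y_t$. The other steps are flips of curves in the reduced boundary. They terminate by special termination \cite{Fu1}, whose proof uses only discrepancies and the Picard numbers of the compact strata. This proves (a).

In (b), $L$ is nef, so an $L_\eps$-negative ray has $S\cdot\rr>0$ and $\E\cdot\rr<0$. We are in Case 1 with $B'$ vertical. The ray contains a curve $\gamma\subset B'$ with $L_1\cdot\gamma\ge-4$, by the bound on the length of extremal rays. If $mL$ is Cartier and $4\eps<(1-\eps)/m$, then $L_\eps=(1-\eps)L+\eps L_1$ forces $L\cdot\gamma=0$. So the step is crepant, and $mL$ remains Cartier and nef on the boundary curves.
\end{proof}

For $P\in\B\cap\Y_0$ let $\chi_P$ be the Euler characteristic of the part of $F_t$ in a small ball around $P$. Then $\chi(F_t)-\chi(F_0)=\int\chi_P\,d\chi$.

\begin{lem}\label{local}
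(a) If $(\Y,\B+S)$ is dlt, then $\chi_P=0$ when $P$ lies on at least two components of $\B+S$, and $\chi_P\ge1$ otherwise.

(b) Suppose that (M1) holds, $(\Y,\B+S)$ is log canonical and $\E=\emptyset$. Then $\chi_P\ge0$. If $\chi_P=0$, then near $P$ the field $\partial_t$ lifts to a holomorphic vector field tangent to $\HH$.
\end{lem}

\begin{proof}
If $P$ lies on one component only, we have the Milnor fibre of a quotient singularity. It has $b_1=0$ by \cite{GS}, so $\chi_P\ge1$.

Otherwise pass to the finite Galois cover of the germ, \'etale in codimension one, on which all components through $P$ become Cartier. It is Cohen--Macaulay and \'etale over $\X$, so it multiplies $\chi_P$ by its degree. By adjunction two of the components meet in a smooth or a nodal curve. In the smooth case the cover is smooth and the divisor has normal crossings. Then $\chi_P=0$, and in (b) the lift exists.

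A node is a log canonical centre of these two components alone. This excludes the dlt case, and also a third component. So in (b) the cover is a deformation $xy=g(u,t)$ of a node, where $u=0$ defines $\HH$ and $g(u,0)\not\equiv0$. The Euler characteristic of its nearby fibre minus $\{u=0\}$ is the number of nonzero roots of $g(\cdot,t)$. If there are none, $g$ is $u^m$ times a unit and the cover is a product. In each case we average the lift over the Galois group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nef}]
Apply Lemma \ref{mmp}(a). Let $E_i^\circ$ be the complement in $E_i$ of the other components of $\B+S$. Then $L|_{E_i}$ is the nef log canonical divisor of a dlt completion of $E_i^\circ$ with reduced boundary. Abundance and the orbifold Bogomolov--Miyaoka--Yau inequality \cite{La} give $L^2\cdot E_i\le3e_{\rm orb}(E_i^\circ)\le3\chi(E_i^\circ)$. By Lemma \ref{local}(a),
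\begin{equation}\label{bmy}
\chi(F_t)-\chi(F_0)\ \ge\ \sum\chi(E_i^\circ)\ \ge\ \tfrac13\sum L^2\cdot E_i\ \ge\ 0 .
\end{equation}
The left side was $0$ at the start and did not increase. So no step changed $\X$, and $L^2\cdot E_i=0$ for all $i$. By specialization $L$ is nef on $\HH\cap\Y_t$, so $F_t$ is of nef type.

Now apply Lemma \ref{mmp}(b). The equalities $L^2\cdot E_i=0$ persist. We get $0\le L_\eps\cdot L\cdot E_i=-\eps\,L\cdot S\cdot E_i\le0$, so $L$ has degree $0$ on all curves of $S\cap\E$. The crepant steps create and destroy only curves of $L$-degree $0$. Therefore
$$\ell(F_0)=L\cdot\HH\cdot S,\qquad \ell(F_t)=L\cdot\HH\cdot(S+\E).$$
If these are equal, then $L\cdot H'\cdot E_i=0$ for every component $H'$ of $\HH$ and every $i$. Moreover $L\cdot E_j\cdot\E=-L\cdot E_j\cdot S=0$. The strict transform of $A$ is supported on $\B$, so $L\cdot A\cdot\E=0$.

But $A|_{E_i}$ is big, since the initial linear system still maps $E_i$ birationally. Hence $L|_{E_i}\equiv0$ for every $i$. Then $-S|_{E_i}$ is nef, which is absurd if $E_i$ meets $S$. Thus $\E=\emptyset$.

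Now $\chi_P=0$ for all but finitely many $P$, and these numbers add up to $0$. By Lemma \ref{local}(b) they all vanish. Patching the local lifts by a partition of unity gives a connection on $\X$ whose trajectories do not reach $\HH$. So $f$ is trivial and (P) holds.
\end{proof}

\section{The ruled case}

Consider a morphism $q:\X\to T$ over $\Delta$, where $T$ is a smooth family of connected affine curves $T_t$. Assume that for $t\ne0$ the general fibre of $F_t\to T_t$ is $\C$ or $\C^*$. Choose a regular function $x$ on $T$ which is proper on $T_0$. For large $R$ and small $t$, let $T_t^R$ be the component of $\{|x|\le R\}\subset T_t$ close to $T_0$, and put $Q=q^{-1}(T_t^R)$. We call $q$ {\it admissible} if the following hold.

\smallskip
(A1) $T_t\setminus\Int T_t^R$ is a union of half-open annuli, over which $q$ is a locally trivial fibration.

(A2) $q|_{F_0}=p\circ s$, where $s:F_0\to\Gamma$ has general fibre $\C$ and $p:\Gamma\to T_0$ is finite. Either $p$ is an isomorphism and the general fibre of $q$ is $\C$, or $\Gamma\cong T_0\cong\C$ and $x$ is a coordinate on $T_0$.
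\smallskip

The degree of $p$ may exceed $1$ even for a trivial family of planes: take $q=u^k+tv$ on $\C^2$.

\begin{lem}\label{adm}
If $F_t$ is ruled and (H) holds, then the ruling gives an admissible $q$.
\end{lem}

\begin{proof}
The regular functions on $\X$ which are constant along the ruling form a normal ring of dimension two. It is finitely generated by Zariski's finiteness theorem. Let $T$ be its spectrum. The ring of $T_0$ embeds in that of $F_0$, so $T_0$ is an integral curve dominated by $F_0$.

The intersection of a general fibre of $F_0\to T_0$ with a ball deforms to the intersection of a line in $F_t$ with that ball. By the maximum principle the latter is a union of discs. So $q|_{F_0}=p\circ s$, with $s$ a ruling over a smooth affine curve $\Gamma$.

The maps $H_1(F_t)\to H_1(T_t)$ and $H_1(F_0)\to H_1(\Gamma)$ are onto with finite kernel. The map $H_1(T_t^R)\to H_1(T_t)$ is injective, again by the maximum principle. By (H) it is bijective, so the complement of $T_t^R$ consists of annuli, and $H_1(F_0)\to H_1(T^R_t)$ is onto. Thus $H_1(T_t^R)$ is generated by loops coming from the smooth part of $T_0$. A singular point of $T_0$ has a connected Milnor fibre which is not a disc \cite{BG}, and it would contribute further classes. Hence $T_0$ is smooth.

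It follows that $p_*:H_1(\Gamma)\to H_1(T_0)$ is bijective. So no puncture of $\Gamma$ maps into $T_0$, that is, $p$ is finite. By the Riemann--Hurwitz formula either $\deg p=1$ or $\Gamma\cong T_0\cong\C$.

Finally, $H^2(F_t;\Z)$ is generated by the components of the degenerate fibres, with the full fibres as the only relations. So each such component has a nonzero class, and by (H) it meets $N_t$. Thus no degenerate fibre lies over the annuli when $R$ is large.
\end{proof}

\begin{lem}\label{func}
Let $q$ be admissible and assume (H). There are a line bundle $\mathcal M$ on $T$, trivial if $T_0\cong\C$, and a regular section $h$ of $q^*\mathcal M$ such that for every large $R$:

1) $h$ is proper on $q^{-1}(T_0^R)$;

2) for small $t$ the zeros of $h$ in $Q$ lie in a compact subset of $\X$ independent of $t$.
\end{lem}

Here and below we trivialize $\mathcal M$ holomorphically near $T_0^R$, and regard $h$ as a function.

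\begin{proof}
Complete the fibres of $s$, and contract the boundary curves lying in them. The section at infinity becomes relatively ample. A multiple of it, twisted by a suitable line bundle from $\Gamma$, has a section with no zeros at infinity. By (A2) this bundle comes from $T_0$, and it extends to $T$. So we get a section $h_0$ on $F_0$ satisfying 1), whose zero divisor $C_0$ is finite over $T_0$. Lift $h_0$ to $\X$.

Let $\hat T$ be the spectrum of the $t$-adic completion of $\mathcal O(T)$, and let $\hat\X=\X\times_T\hat T$. By Hensel's lemma the zero divisor of the lift has an open and closed part $C\subset\hat\X$ which is finite over $\hat T$ and has central fibre $C_0$.

The generic fibre of $q$ is a form of $\C$ or $\C^*$, so its Picard group is torsion. Hence a multiple of $C$ is linearly equivalent to $\sum n_jG_j$ plus a pull-back from $\hat T$. Here the $G_j\subset\X$ are the components of the degenerate fibres. Restricting to $F_0$ gives $\sum n_j[G_j]=0$ in $H^2(F_0;\Q)$. By (H) the same holds on $F_t$. The Picard variety of a completion of $F_t$ comes from the base curve, so a multiple of $\sum n_jG_j$ is equivalent to a pull-back from $T$. Line bundles on $\hat T$ are determined by their restrictions to $T_0$. Thus some multiple $mC$ is the zero divisor of a section $\hat h$ of $q^*\mathcal M$ on $\hat\X$, for a line bundle $\mathcal M$ on $T$.

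By flatness $\hat h=\sum e_ih_i$ with $e_i\in\mathcal O(\hat T)$, where the $h_i$ are sections on $\X$ whose orders at the ends of the generic fibre of $q$ are at least those of $\hat h$. (If the two ends are conjugate, they remain so over $\hat T$, by (A1).) Replace the $e_i$ by close approximations in $\mathcal O(T)$. We obtain $h$, which agrees with $\hat h$ on $F_0$ and does not vanish identically on any $G_j$. On $F_0$ it is $h_0^m$ times a unit, so 1) holds.

On a general fibre of $q$, $h$ has at most $\deg(mC/\hat T)$ zeros, and that many lie close to $C_0$. Also $h$ vanishes on no component of a fibre in $Q$: this is clear for the $G_j$, and the other fibres are irreducible and pass close to $F_0$. This gives 2).
\end{proof}

Consider a connected component of the boundary of a completion of $Q$. It consists of a horizontal curve and negative definite vertical parts. By 2), the divisor of $h$ near it is supported on the boundary. The negativity lemma shows that the orders of $h$ along all these curves have the sign of its order along the horizontal curve. So {\it $h$ is proper on $Q$ if it has poles at all ends of the general fibre}. This is automatic when the fibre is $\C$.

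\begin{pr}\label{morse}
In the situation of Lemma \ref{func}, if $h$ is proper on $Q$, then (P) holds. In particular, (H) implies (P) when $F_t$ is ruled.
\end{pr}

\begin{proof}
Choose $R$ large, then $\rho$ large, then $t$ small. Put
$$Q_r=\{|h|\le r\}\subset Q,\qquad V=q^{-1}(\partial T_t^R),\qquad V_r=V\cap Q_r .$$
Every component of $Q_r$, and of its intersection with a fibre of $q$, contains a zero of $h$. So $\iota_t$ identifies $Q_\rho$ with the corresponding subset of $F_0$, whose interior is standard and contains a given core. By (A1), $\Int Q$ is standard in $F_t$. Thus $H_*(Q,Q_\rho)=0$, and we must show that $\Int Q_\rho$ is standard in $\Int Q$.

{\it Step 1: the boundary.} Call a point of $V\setminus V_\rho$ {\it polar} if it is critical for the restriction of $h$ to its fibre. In the first alternative of (A2), $h$ is a polynomial on each fibre in $V$ and $\{|h|\le\rho\}$ is a disc there. So there are no polar points.

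In the second alternative, the critical values of $h$ on the fibres are algebraic functions $c_\nu(x,t)$. Expand them first at $t=0$ and then at $x=\infty$. Those which are bounded as $t\to0$ are smaller than $\rho$ on $|x|=R$. For the others, on $|x|=R$,
$$c_\nu=\lambda_\nu t^{-a_\nu}x^{\alpha_\nu}(1+o(1)),\qquad x\,\partial_xc_\nu/c_\nu=\alpha_\nu+o(1),$$
with $\lambda_\nu\ne0$ and $a_\nu>0$. Different pairs $(a_\nu,\alpha_\nu)$ give moduli of different orders of magnitude. So there are regular values $\rho=r_0<\dots<r_{n-1}$ of $|h|$, and $r_n=\infty$, such that each interval $(r_{i-1},r_i)$ contains the $|c_\nu|$ of exactly one pair $(a,\alpha)$. If there are no polar points, put $n=1$ and $\alpha=1$. The forms $d|h|$ and $d|x|$ are proportional on $V\setminus V_\rho$ only at polar points. If $\alpha\neq0$, the factor has the sign of $\alpha$.

Suppose that polar points exist. Since $\Gamma\cong\C$, $V_\rho$ is a solid torus. Hence each $V_{r_i}$ is a connected bundle over the circle. By the maximum principle its fibre is a union of discs or a single annulus. In the second case no polar point lies outside, so $i=n$. Thus $V_{r_i}$ is a solid torus for $i<n$, and $H_1(V_{r_i},V_\rho)$ is finite. Moreover
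\begin{equation}\label{jump}
H_1(V_{r_i},V_{r_{i-1}})\ne0\qquad(1\le i\le n).
\end{equation}
Indeed, either several discs merge, so that $V_{r_{i-1}}$ winds more than once in $V_{r_i}$, or $V_{r_i}$ is homotopy equivalent to a torus or a Klein bottle, whose $H_1$ is not cyclic.

{\it Step 2: $H_*(Q_{r_i},Q_{r_{i-1}})=0$ for all $i$.} For a Runge pair of Stein surfaces the relative homology vanishes above degree $2$ and is torsion free in degree $2$ \cite{AN}. Let $r=r_i$ with $0<i<n$. Apply this to the interiors of $(Q,Q_r)$. Since $H_*(Q,Q_\rho)=0$, the homology of $(Q_r,Q_\rho)$ is a torsion free group in degree $1$.

Now put $J=\{\rho\le|h|\le r\}$. A collar of the face $\{|h|=r\}$ is a sublevel set of $|1/h|$, so it is Runge in $\Int J$. Therefore $H^3(J,\{|h|=r\})=0$. By Lefschetz duality, $H_1(Q_r,Q_\rho\cup V_r)=0$. So $H_1(Q_r,Q_\rho)$ is a quotient of the finite group $H_1(V_r,V_\rho)$, and it vanishes. The claim follows.

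{\it Step 3: every interval has $\alpha>0$ and contains no critical value of $|h|$.} Suppose first that $\alpha\ne0$. The critical points of $h$ in this range lie off $V$. They are isolated, since a critical curve would reach $V$.

If $\alpha>0$, there is a vector field which decreases $|h|$ away from these points and points into $Q$ along $V$. Then $Q_{r_i}$ is obtained from $Q_{r_{i-1}}$ by attaching $2$-cells, as many as the sum of the Milnor numbers. By Step 2 there are none.

If $\alpha<0$, we can make such a field point out of $Q$ along $V$. Then $Q_{r_i}$ is obtained from $Q_{r_{i-1}}\cup V_{r_i}$ by attaching $2$-cells. Since $\chi(V_{r_i},V_{r_{i-1}})=0$, there are again none, and (\ref{jump}) contradicts Step 2.

Let $\alpha=0$. Then the values $c_\nu$ on $|x|=R$ stay in small discs. Choose disjoint closed discs in $\{r_{i-1}<|c|<r_i\}$ whose interiors contain these values and the critical values of $h$. Outside them $h$ is a fibration. So $H_*(Q_{r_i},Q_{r_{i-1}})$ is the direct sum of the groups $H_*(U,\Sigma)$, where $U$ is the preimage of a disc and $\Sigma$ is the level curve over a point of its boundary. All these groups vanish.

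The boundary of $U$ consists of $U\cap V$ and two copies of $\Sigma\times[0,1]$. By Lefschetz duality $H_*(U,\Sigma\cup(U\cap V))=0$, and hence $H_*(U\cap V,\partial\Sigma)=0$. Each component of $U\cap V$ is a bundle over a circle with fibre a disc or an annulus. It has the homology of one circle of $\partial\Sigma$. So it is a solid torus, and that circle meets each of its discs once. Thus $h$ has degree one on these discs, and $U$ contains no polar point. This is a contradiction.

We now have a vector field on $Q\setminus\Int Q_\rho$ which decreases $|h|$ everywhere and points into $Q$ along $V$. Its flow presents $\Int Q$ as $\Int Q_\rho$ with an open collar attached along the face $\{|h|=\rho\}$. So $\Int Q_\rho$ is standard in $\Int Q$.
\end{proof}

\section{The remaining cases}

\subsection{Spherical general fibre}
This is the only place where we use the canonical bundle.

\begin{pr}\label{sph}
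Suppose that the relative canonical bundle is trivial, $F_t$ is spherical and (H) holds. Then (P) holds.
\end{pr}

\begin{proof}
On the spherical completion $(S,D)$ of the generic fibre we have $K_S\sim-\lambda D$ with $\lambda\ge2$. Filter the regular functions by their pole order along $D$. By Kawamata--Viehweg vanishing the graded ring is $\bigoplus_jH^0(D,\lfloor jD|_D\rfloor)$. This is a noncyclic quotient singularity, and it is Gorenstein because $(K_S+D)|_D=(1-\lambda)D|_D$. So it is a simple singularity $\{g_0=0\}$ of type $D_\mu$ or $E_\mu$. After a weighted triangular change of coordinates, the generic fibre is
$$g_0(z)+\sum\sigma_i(t)\,m_i(z)=0,\qquad z\in\C^3,$$
where the $m_i$ form a monomial basis of the Milnor algebra. Thus $H_2(F_t)$ is the root lattice of this type.

Rescale the $z_j$ and the $\sigma_i$ according to their weights, by the least power of $t$ which makes all of them regular on $\X$. The equation then defines a family $\X'$ and a morphism $\X\to\X'$ which is an isomorphism for $t\neq 0$. Not all of the $\sigma_i(0)$ and $z_j|_{F_0}$ vanish.

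Suppose that $F_0$ maps to a point. By (H) the Milnor fibre at this point carries $H_2(F_t)$, so its Milnor number is at least $\mu$. In the versal deformation of a simple singularity this forces $\sigma(0)=0$ and $z=0$, which we have excluded.

Suppose that $F_0$ maps onto a dense part of a curve. Near a general point of the curve, choose a function on $\X'$ which is nonconstant on it and whose level curves in the fibres are discs. The maximum principle shows, as in Lemma \ref{adm}, that $F_0$ is ruled. In a smooth completion of $F_0$, the classes from $H_2(F_0)$ are orthogonal to a fibre, to the section at infinity and to the canonical class. The classes orthogonal to the first two have an orthogonal basis $e_i$ with $e_i^2=K\cdot e_i=-1$. So all roots of $H_2(F_0)$ have the form $e_i-e_j$. This is impossible for a lattice of type $D$ or $E$.

Hence $F_0$ dominates the integral surface $\X'_0$. An element of $\mathcal O(\X')$ divisible by $t$ in $\mathcal O(\X)$ is then divisible by $t$ in $\mathcal O(\X')$, so $\X=\X'$. All fibres of $\X'$ near $0$ are transverse to all large weighted spheres, and (P) follows.
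\end{proof}

\subsection{The mixed case}

\begin{pr}\label{mix}
Suppose that $F_t$ is of nef type, $F_0$ is ruled, (H) holds and $\pi_1^\infty(F_0)\cong\pi_1^\infty(F_t)$. Then (P) holds.
\end{pr}

\begin{proof}
{\it Step 1: $W$ is an $h$-cobordism.} Since $M_t$ is aspherical, so is $M_0$, and they are homeomorphic \cite[Theorem 2.1.2]{AFW1}. The base of the ruling of $F_0$ is therefore $\C$, and $M_0$ is the boundary of a negative definite tree of rational curves. In particular $b_1(M_t)=b_1(F_t)=0$.

By (H), $W$ is a homology cobordism built with $1$- and $2$-handles. Following Agol \cite{Ag}, Friedl, Misev and Zentner proved that for such a cobordism from a manifold to itself the outer boundary induces an isomorphism on $\pi_1$ \cite[Theorem 1.5]{FMZ}. So $\pi_1(M_t)\cong\pi_1(W)$; if the homeomorphism reverses orientation, apply their theorem to $W\cup(-W)$.

The resulting map $M_0\to M_t$ has degree one. It is onto on $\pi_1$, hence bijective on $\pi_1$ by residual finiteness, and it is homotopic to an orientation preserving homeomorphism. The relative chain complex of the universal covers is now a surjection of free modules of equal rank. Such a map is bijective, so $M_0\to W$ is a homotopy equivalence.

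{\it Step 2: a $\C^*$-fibration.} Take a nef completion $(S,D)$ of the generic fibre. Here $D$ is a tree of rational curves. Let $D^\flat$ be the union of the components $C\ne D$ with $L\cdot C=0$. Such a component is either {\it toric} (it contains two nodes of $D$ and no singular point of $S$) or {\it dihedral} (one node and two $A_1$ points). In both cases $C^2\in\Z$. Contract toric $(-1)$-curves as long as possible.

We claim that some $C\subset D^\flat$ has $C^2\ge0$. Otherwise toric curves have $C^2\le-2$ and dihedral ones have $C^2\le-1$. Then $D^\flat$ is negative definite, unless it is a chain with two dihedral ends. In that case it is all of $D$ and is negative semidefinite, which is impossible since $D$ supports an ample divisor. So, by the Schur complement formula, the block of the inverse intersection matrix belonging to the components outside $D^\flat$ is not negative semidefinite.

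Up to a universal sign, this block is the linking matrix of the regular Seifert fibres over these components. Their base orbifolds are hyperbolic, or else $D$ is irreducible and $M_t$ is a Nil manifold. So these fibres are, up to isotopy and orientation, fibres of the JSJ pieces. In $M_0$ they are thus parallel copies of fibres over vertices of a negative definite tree, and the block is negative semidefinite. This proves the claim.

Blow up a node on $C$ until $C^2=0$. Then $C$ or $2C$ is the fibre over $\infty$ of a fibration $x:S\to\PP^1$. It restricts to a fibration $F_t\to\C$ with general fibre $\C^*$, which is onto because $b_1(F_t)=0$. The valuation of $F_0$ restricts to a divisorial valuation on the field generated by $x$ over $\C(\Delta)$. So after an affine change of $x$, this function is regular on $\X$ and nonconstant on $F_0$. It defines $q:\X\to T=\C\times\Delta$.

{\it Step 3: $q$ is admissible.} Take $R$ so large that $|x|<R$ on $N$. A degenerate fibre either contains a line or is a multiple $\C^*$ (see \cite{Mi}). Suppose that it lies over $|x|\ge R$. A line would make its boundary loop trivial in $\pi_1(W)=\pi_1(M_t)$, which is impossible for the nef type. A multiple $\C^*$ over $b$ would give a connected cyclic cover of $F_t$, by extracting a root of $x-b$, which is trivial over $N_t$. This contradicts (H).

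So (A1) holds, and $\{|x|\ge R\}\subset F_t$ is homotopy equivalent to the Seifert piece of $M_t$ over $C$. Its fundamental group injects into $\pi_1(W)$.

Suppose that $x$ is nonconstant on the general line of the ruling $s$ of $F_0$. Take such a line disjoint from $N$, and a large circle on it. Moved into $F_t$, this circle lies in $\{|x|\ge R\}$ and has nonzero winding number for $x$. Yet it bounds a disc outside $N_t$, a contradiction. So $x$ is a polynomial in $s$ on $F_0$, which is (A2).

{\it Step 4: the function $h$ of Lemma \ref{func} is proper on $Q$.} If $C$ is dihedral, there is only one horizontal boundary curve, and $h$ has a pole along it. If $C$ is toric, there are two sections $D_1,D_2$, which lie in different components of $D\setminus C$. Suppose that $h$ has no pole along $D_1$. Let $\Theta\subset\Int Q$ be a thin torus around $D_1$, lying over a circle close to $|x|=R$. It is incompressible in $W$.

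If $h$ vanishes along $D_1$, then $|h|<\rho$ on $\Theta$. Otherwise, by the remark after Lemma \ref{func}, $h|_{D_1}$ has no zeros or poles in $|x|\le R$. This holds for every $R$ when $t$ is small, so $h|_{D_1}=t^{-a}(\lambda+O(t))$ with a constant $\lambda\ne0$. In all cases $h(\Theta)$ lies either in the disc $\{|c|<\rho\}$ or in a second disc disjoint from it.

The preimage under $h$ of these one or two discs is Runge in $\Int Q$. It contains $N_t$ and $\Theta$ in different components, since the component containing $N_t$ stays close to $F_0$. Hence a strictly plurisubharmonic Morse exhaustion of $\Int Q$ has a sublevel set $U'\sqcup U''$ with $N_t\subset\Int U'$ and $\Theta\subset U''$. So $\Int Q\setminus N_t$, which is homotopy equivalent to $W$, is built from $(U'\setminus N_t)\sqcup U''$ with handles of index at most $2$.

Pass to the cover $\tilde W$ with group $\pi_1(\Theta)$. The map
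$$H_2(\widetilde{U'\setminus N_t})\oplus H_2(\tilde U'')\to H_2(\tilde W)$$
is injective. The first summand maps onto $H_2(\tilde W)$, by Step 1. The second contains the class of a lift of $\Theta$, which is nonzero in $H_2(\tilde W)$ because $W$ is aspherical. This is a contradiction.

So $h$ is proper, and Proposition \ref{morse} gives (P).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fam}]
If $F_0$ is of nef type, apply Proposition \ref{nef}: the Euler characteristics agree by (H), and $\ell$ depends only on $\pi_1^\infty$. If $F_t$ is ruled or spherical, apply Proposition \ref{morse} or \ref{sph}. By Lemma \ref{types}, in the remaining case $F_t$ is of nef type and $F_0$ is not. Then $\pi_1^\infty(F_0)$ is infinite, so $F_0$ is ruled and Proposition \ref{mix} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear. Assume (iii). Write $f=P\circ g$, where $g$ has connected general fibre. Since $c$ is a regular value and $g$ is onto, $P$ is unramified over $c$. So near $c$ the map $f$ is a disjoint union of restrictions of $g$, and we may assume that $F_t$ is connected. Then $F_c$ is connected too, and $f$ is a family near $c$, with trivial relative canonical bundle. In $f^{-1}(\Delta)$ the map $\iota_t$ is homotopic to the inclusion, so (H) holds. Theorem \ref{fam} and Lemma \ref{triv} give (i).
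\end{proof}

\section{Algorithm}

We now prove Theorem \ref{algo}. Let $f\in\overline\Q[x,y,z]$ be nonconstant.

\smallskip
{\bf Algorithm for the set $B(f)$.}

1) Compute the finite sets $K_0(f)\subset K(f)$ of algebraic numbers as in \cite{JK1,JK2}. Recall that $K_0(f)\subset B(f)\subset K(f)$.

2) For each $c\in K(f)\setminus K_0(f)$ do the following.

a) Choose a disc $\Delta$ of rational radius centred at $c$ with $\Delta\cap K(f)=\{c\}$, and an algebraic number $t\in\Delta\setminus\{c\}$.

b) Triangulate the semialgebraic set $f^{-1}(\Delta)$ compatibly with $F_c$ and $F_t$ \cite{BPR}. Check whether both inclusions induce isomorphisms in integral homology.

c) Choose a sphere of rational radius larger than all critical values of the norm on $F_c$ and $F_t$. Triangulate its intersections with these surfaces, which are closed orientable $3$-manifolds. Check whether their components have isomorphic fundamental groups. The isomorphism problem is decidable for this class of groups (see \cite{AFW2}).

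3) $B(f)$ consists of $K_0(f)$ and of those $c$ which fail test b) or test c).

\smallskip
The algorithm terminates, and it is correct by Theorem \ref{main}.

\medskip
{\bf Conclusion.} For three complex variables the bifurcation set is determined by two classical invariants, and its topological and smooth versions agree on regular values. We have not estimated the complexity of the algorithm, nor decided which critical values are also atypical at infinity. The proof depends on the geometry of surfaces, and it says nothing about four or more variables or about real polynomials.

\end{document}
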